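\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\Ric{{\mathrm{Ric}}}
\def\Rm{{\mathrm{Rm}}}
\def\KC{K_{\mathbb C}}
\def\Ath{{\mathcal A}_\theta}
\def\heat{(\partial_t-\Delta)}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\scal}{scal}

\title[Ancient Ricci flows with small Weyl tensor]{Ancient Ricci Flows with Uniformly Positive Isotropic Curvature or Small Weyl Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

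\begin{abstract}
We classify the complete ancient Ricci flows of dimension $n\geq4$ with uniformly positive isotropic curvature, assuming neither noncollapsing nor a curvature bound. The universal cover is a shrinking sphere, a shrinking cylinder, the Bryant soliton or Perelman's solution. The same conclusion holds if the Weyl tensor is small compared with the scalar curvature, with a constant which is optimal for $n=4$ and has the optimal order in $n$. We also classify the complete locally conformally flat ancient solutions in every dimension $n\geq3$.
\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53E20, 53C21, 53C24}

\section{Introduction}

A solution of the Ricci flow $\partial_tg=-2\,\Ric$ on a connected manifold $M^n$ is \emph{ancient} if it exists on a time interval $(-\infty,T)$, and \emph{complete} if each metric $g(t)$ is complete. For every $n\geq3$ there are four classical nonflat, simply connected, rotationally symmetric examples:
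\begin{itemize}
\item the shrinking round sphere $\SS^n$;
\item the shrinking round cylinder $\SS^{n-1}\times\RR$;
\item the Bryant steady soliton on $\RR^n$;
\item Perelman's solution on $\SS^n$ (see~\cite{P2,BDNS}).
\end{itemize}
We call them, together with their parabolic rescalings and time translates, the \emph{model solutions}.

Catino, Mantegazza and Mazzieri~\cite{CMM} proved that, for $n\geq4$, a complete ancient solution whose Weyl tensor vanishes identically is rotationally symmetric. Later work has concentrated on $\kappa$--noncollapsed solutions. In dimension three these were classified by Brendle~\cite{B20} and by Brendle, Daskalopoulos and Sesum~\cite{BDS}. For $n\geq4$ the relevant hypothesis is that the flow be \emph{uniformly PIC}, that is, for some constant $\theta>0$,
\begin{equation}\label{upic}
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\,\geq\,\theta\,|\Rm|
\end{equation}
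in every orthonormal four--frame, and $\Rm\neq0$ everywhere. Li and Zhang~\cite{LZ}, Brendle and Naff~\cite{BN}, and Brendle, Daskalopoulos, Naff and Sesum~\cite{BDNS} classified the $\kappa$--noncollapsed, uniformly PIC ancient solutions with bounded nonnegative complex sectional curvature. Boundedness and nonnegativity were then shown to be automatic by Cho and Li~\cite{CL} for $n=4$ and $n\geq12$ and, after work of Z.~Chen and of Cho~\cite{Cho}, by Brendle and Tsiamis~\cite{BT} for all $n\geq 4$. A related classification is due to Hebbar~\cite{Heb}. All these classifications assume noncollapsing. Our main result removes this assumption.

\begin{teo}\label{main}
Let $(M^n,g(t))$, $n\geq4$, be a complete, uniformly PIC, ancient solution to the Ricci flow. Then its universal cover is a model solution.
\end{teo}

Uniformity is necessary, since in every dimension $n\geq 3$ there are collapsed ancient solutions on $\SS^n$ with positive curvature operator~\cite{BBLL}. Note also that $M$ itself may be collapsed, as $\SS^{n-1}\times\SS^1$ shows.

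Theorem~\ref{main} allows us to replace the hypothesis $W=0$ of~\cite{CMM} by an inequality, with no condition on the Ricci tensor. We write $R$ for the scalar curvature and $|W|^2=W_{ijkl}W^{ijkl}$.

\begin{teo}\label{gap}
Let $(M^n,g(t))$, $n\geq4$, be a complete ancient solution to the Ricci flow with $R>0$ and $|W|\leq c\,R$, where $c$ is a constant with
$$
c<\frac1{\sqrt6}\quad\text{if } n=4,\qquad\qquad c\leq\frac{1}{100(n-1)(n-2)}\quad\text{if } n\geq5 .
$$
Then $W\equiv0$ and the universal cover is a model solution.
\end{teo}

The constant for $n=4$ is optimal, because $|W|=R/\sqrt6$ on $\mathbb{CP}^2$. On $\SS^{n-2}\times\RR^2$ one has
$$
|W|=\frac{2R}{(n-2)\sqrt{(n-1)(n-3)}}\,,
$$
so for $n\geq5$ the theorem fails if $1/100$ is replaced by $3$. We do not determine the best constant in these dimensions.

In the conformally flat case we can also treat dimension three.

\begin{teo}\label{lcf}
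Let $(M^n,g(t))$, $n\geq3$, be a complete ancient solution to the Ricci flow such that each $g(t)$ is locally conformally flat. Then its universal cover is the static Euclidean space or a model solution.
\end{teo}

A complete steady gradient soliton, $\Ric=\nabla^2f$, generates a flow defined for all times~\cite{Z2}. The Bryant soliton is the only model with this property, and all its isometries fix the tip. We thus obtain the following extension of the classification of locally conformally flat steady solitons~\cite{CC,CM}.

\begin{cor}
A complete steady gradient Ricci soliton of dimension $n\geq4$ which is uniformly PIC, or satisfies the curvature hypotheses of Theorem~\ref{gap}, is the Bryant soliton up to scaling.
\end{cor}

To prove Theorem~\ref{main} we show that the universal cover is noncollapsed and has bounded curvature, and then apply~\cite{BN,BDNS}. The starting point is a dichotomy for blow--up sequences which needs no volume bound. It lets us extract from a Type~II solution a smooth steady soliton. This soliton contains necks, and we follow them through entire time slices of the original flow. The results of~\cite{CMM} are not used.

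\section{Notations and preliminaries}

In an orthonormal frame, $R_{ijij}$ is a sectional curvature, and
\begin{equation}\label{weyl}
R_{ijkl}=W_{ijkl}+A_{ik}g_{jl}-A_{il}g_{jk}+A_{jl}g_{ik}-A_{jk}g_{il},\qquad
A=\frac1{n-2}\Big(\Ric-\frac{R\,g}{2(n-1)}\Big).
\end{equation}
We denote by $\KC(x,t)$ the least complex sectional curvature, that is, the minimum of $\Rm(z,w,\bar z,\bar w)$ over unitary pairs $z,w\in T_xM\otimes\mathbb C$. It is a lower bound for the sectional curvatures. The condition $\KC\geq0$ is also called \emph{weakly PIC2}. It implies that $|\Rm|\leq C(n)R$ and that $g(t)$ is nonincreasing.

For $n\geq4$, let $\Ath$ be the class of complete flows on $M^n\times(-\infty,0]$ which satisfy $\KC\geq0$ and~\eqref{upic}; here $\Rm$ is allowed to vanish. This class is closed under rescalings, coverings and complete smooth limits.

A \emph{segment} is a minimizing unit speed geodesic. A metric of nonnegative sectional curvature is \emph{$\kappa$--noncollapsed at scale $r$} if $\vol B(x,r)\geq\kappa r^n$ whenever $R\leq r^{-2}$ on $B(x,r)$. A flow is \emph{noncollapsed} if this holds with one $\kappa>0$ at all scales and times. We use freely Shi's estimates, Hamilton's compactness theorem, the Cheeger--Gromov--Taylor injectivity radius estimate (see~\cite{KL,MT}) and the comparison theorems of~\cite{CE}.

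We first recall four known results.

\begin{lemma}[{\cite{Chen}, \cite[Corollary 2.4]{CL}}]\label{mp}
Let $\phi$ be a continuous function on a complete ancient solution. If $\heat\phi\geq\phi^2$ in the barrier sense wherever $\phi<0$, then $\phi\geq0$.
\end{lemma}

\begin{lemma}[\cite{CL,BT}]\label{pic2}
A complete, uniformly PIC, ancient solution has $\KC\geq0$.
\end{lemma}

Noncollapsing plays no role in Lemma~\ref{pic2}. For $n=4$ it is~\cite[Lemma 4.4]{CL}. For $n\geq5$, the Ricci tensor is uniformly two--positive by~\cite[Proposition 3.1]{CL}, so $\Rm$ lies in one of the cones of~\cite[Theorem 1.3]{BT} (for $n\geq12$ those of~\cite{B19} suffice). By~\cite[Theorem 3.3]{CL} it lies in all of them. Hence the flow is weakly PIC1, and then weakly PIC2 by~\cite[Proposition 6.2]{LN}.

\begin{lemma}[\cite{B20,BDS,BN,BDNS}]\label{kappa}
Consider a complete, simply connected, nonflat, noncollapsed ancient solution with bounded curvature. If it belongs to $\Ath$, or if $n=3$, then it is a model solution.
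\end{lemma}

In an evolving orthonormal frame we have $\heat\Rm=Q(\Rm)$, with $Q$ quadratic. Let $I$ be the curvature tensor of the unit sphere. A closed, convex, $O(m)$--invariant cone $\mathcal C$ of algebraic curvature tensors on $\RR^m$ is called \emph{admissible} if $I$ lies in its interior and, for all $X\in\mathcal C\setminus\{0\}$, we have $\scal X>0$ and $Q(X)$ lies in the interior of the tangent cone $T_X\mathcal C$.

\begin{lemma}[{\cite[Sections 3 and 4]{BHS}}]\label{cones}
Let $\mathcal S$ be a set of algebraic curvature tensors on $\RR^m$, $m\geq3$, whose trivial extensions to $\RR^m\times\RR$ satisfy~\eqref{upic}. Suppose that for each admissible cone $\mathcal C\supset\mathcal S$ there is $\delta>0$ such that
\begin{equation}\label{improve}
X-\delta\,(\scal X)\,I\in\mathcal C\qquad\text{for all }X\in\mathcal S.
\end{equation}
Then $\mathcal S$ consists of multiples of $I$.
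\end{lemma}

Indeed, by~\eqref{improve} the inclusion $\mathcal S\subset\mathcal C$ persists along any continuous family of admissible cones. For $m\geq4$ the set $\mathcal S$ is uniformly PIC1, and the two families in~\cite[Section 4]{BHS} lead to the ray spanned by $I$. For $m=3$ one uses Hamilton's cones $\{\Ric\geq a\scal\}$, $0<a<1/3$. Property~\eqref{improve} holds for the set of curvature tensors of any complete ancient solution; see~\cite{Yok} and~\cite[proofs of Theorems 3.2 and 3.3]{CL}.

The remaining lemmas of this section are variants of standard facts.

\begin{lemma}[{cf.~\cite[Proposition 6.6]{B19}}]\label{smp}
Let $g(t)$, $t\in(-a,0]$, be a possibly incomplete Ricci flow on a connected manifold, satisfying $\KC\geq0$ and~\eqref{upic}. If $\KC(x,0)=0$, then $\KC\equiv0$. If in addition $R(x,0)>0$, then near $(x,0)$ the flow is the product of an $(n-1)$--dimensional flow and an interval tangent to $\ker\Ric$.
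\end{lemma}

\begin{proof}
The invariance of the PIC2 cone gives $\heat\KC\geq0$ in the barrier sense, so the first claim is the strong maximum principle.

Near $(x,0)$ the isotropic curvatures are positive. For $t<0$, the complex planes of zero curvature are preserved by parallel transport~\cite{BS}. The local holonomy is therefore not $SO(n)$, since averaging would give $R=0$. If it were irreducible, Berger's theorem would make the metric K\"ahler, quaternionic--K\"ahler, or locally symmetric of nonconstant curvature. None of these has positive isotropic curvature (in the last case by~\cite{MM}), and neither does a product of two factors of dimension at least two. So the metric splits off a line. This line is all of $\ker\Ric$, by~\eqref{upic} and $\KC\geq0$. It is annihilated by $\partial_t\Ric=\Delta_L\Ric$, hence is independent of $t$. The splitting extends to $t=0$ by continuity.
\end{proof}

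\begin{lemma}\label{tri}
A complete ancient solution with nonnegative sectional curvature is either flat at all times or has $R>0$ everywhere. A simply connected nonflat flow in $\Ath$ is either the shrinking cylinder or has $\KC>0$ everywhere.
\end{lemma}

\begin{proof}
We may assume $M$ simply connected. If $R(x,t_0)=0$, then $g(t)$ is Euclidean for $t\leq t_0$ by the strong maximum principle. For $t\geq t_0$ we have $\Omega=B_{t_0}(x,r)\subset B_t(x,r)$, and Petrunin's estimate~\cite{Pet} gives $\int_{B_t(x,r)}R\leq C(n)r^{n-2}$. As $\frac{d}{dt}\vol_t\Omega=-\int_\Omega R$, we get
$$
\vol_tB_t(x,r)\geq\omega_nr^n-C(n)(t-t_0)r^{n-2}.
$$
Letting $r\to\infty$, the Bishop--Gromov theorem shows that $g(t)$ is flat.

Suppose now that a nonflat flow in $\Ath$ has $\KC(x,t_0)=0$. By Lemma~\ref{smp} and de Rham's theorem it splits as $N\times\RR$ for $t\leq t_0$, and $N$ is a round sphere by Lemma~\ref{cones}. Then $M$ has two ends, so every time slice contains a line, and we may take $t_0=0$.
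\end{proof}

If a complete ancient solution has $\KC\geq0$ and bounded curvature on compact time intervals, Hamilton's Harnack inequality holds~\cite{B09}. In particular
\begin{equation}\label{harnack}
\partial_tR\geq0 .
\end{equation}

\begin{lemma}[{cf.~\cite[11.6]{P1}}]\label{volcurv}
If a flow in $\Ath$ has bounded curvature and $\vol B_0(x,1)\geq v>0$, then $R\leq C(n,v,L)$ on $B_0(x,L)\times(-\infty,0]$ for every $L$.
\end{lemma}

\begin{proof}
Otherwise, point selection in $B_0(x,L+1)$, inequality~\eqref{harnack} and the Bishop--Gromov theorem produce a nonflat blow--up limit in $\Ath$ with bounded curvature and Euclidean volume growth. This contradicts~\cite[11.4]{P1}, which holds for $\KC\geq0$ by~\cite[Lemma 4.5]{CRW}.
\end{proof}

\begin{lemma}[{cf.~\cite[Section 7]{P1}}]\label{reduced}
Consider a flow in $\Ath$ with bounded curvature. If there are $\kappa>0$ and $t_k\to-\infty$ such that $g(t_k)$ is $\kappa$--noncollapsed at all scales $r\leq\sqrt{|t_k|}$, then the flow is noncollapsed.
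\end{lemma}

\begin{proof}
Let $\ell$ be the reduced distance based at an arbitrary point $(x,t)$, and let $\tau=t-t_k$ with $k$ large. At time $t_k$ there is a point $q$ with $\ell(q)\leq n/2$. The Harnack inequality gives $|\nabla\ell|^2+R\leq C\ell/\tau$, see~\cite[7.2]{P1}. Hence $\ell$ and $\tau R$ are at most $C(n)$ on $B_{t_k}(q,\sqrt\tau)$, and the reduced volume at time $t_k$ is at least $c(n)\kappa$. By monotonicity this bound holds at all times before $t$. The argument of~\cite[7.3]{P1}, together with~\eqref{harnack}, gives noncollapsing at $(x,t)$ at all scales, with a constant depending only on $n$ and $\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Given pointed flows $(M_k,g_k(t),x_k)$ in $\Ath$, let $B_k(L)$ be the $g_k(0)$--ball of radius $L$ about $x_k$. We call the sequence \emph{normalized} if
$$
R(x_k,0)=1\qquad\text{and}\qquad R\leq4\ \text{ on }B_k(k)\times[-k,0].
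$$
No volume bound is assumed.

\begin{lemma}\label{dich}
Every normalized sequence has a subsequence for which one of the following holds at time $0$.
\begin{itemize}
\item[(P)] For every $L$, $\ \liminf_k\inf_{B_k(L)}\KC>0$.
\item[(C)] For every $L$, uniformly on $B_k(L)$, the curvature tensor converges in suitable frames to that of the round cylinder with $R=1$, while $\nabla\Rm\to0$ and $\partial_tR\to\frac2{n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(y_k,s_k)$ be points with $d_0(x_k,y_k)+|s_k|$ bounded. Pull back $g_k(s_k+t)$, $t\in(-1,0]$, to the unit ball $\mathbb B\subset\RR^n$ by the exponential map of $g_k(s_k)$ at $y_k$. The sectional curvatures lie in $[0,2]$, so there are no conjugate points in $\mathbb B$. By Shi's estimates a subsequence converges smoothly to a Ricci flow on $\mathbb B\times(-1,0]$, which we call a \emph{local limit}. The $C^\infty_{loc}$ closure $\mathcal L$ of the set of all local limits is compact. The curvature tensor at any point of a member of $\mathcal L$ also occurs at the center $(0,0)$ of some member: for local limits it suffices to move $(y_k,s_k)$, and the property passes to the closure.

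Suppose that (P) fails. We pass to a subsequence, and define $\mathcal L$ using it, such that $\KC(y_k,0)\to0$ for some $y_k$ at bounded distance from $x_k$. Applying Lemma~\ref{smp} to local limits along a finite chain of overlapping neighborhoods, first in space and then backwards in time, we find that $\KC\to0$ uniformly on each $B_k(L)\times[-L,0]$. So every member of $\mathcal L$ has $\KC\equiv0$, and splits locally as $N^{n-1}\times\RR$ wherever $R>0$.

Let $\mathcal S$ consist of $0$ and of the curvature tensors of all these factors $N$, in all orthonormal frames. It is a compact set. We verify~\eqref{improve}, adapting the argument of~\cite{BHS,CL}. Let $\mathcal C\supset\mathcal S$ be admissible. By compactness there is $\tau>0$ such that $\psi(Q(Y))\geq\tau|Y|^2$ whenever $Y\in\partial\mathcal C$ and $\psi$ is a unit linear functional with $\psi\geq0$ on $\mathcal C$ and $\psi(Y)=0$. For small $\delta>0$, let $\lambda\geq0$ be the least number such that
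$$
X+(\lambda-\delta\scal X)I\in\mathcal C\qquad\text{for all }X\in\mathcal S .
$$
If $\lambda>0$, then $Y=X+(\lambda-\delta\scal X)I\in\partial\mathcal C$ for some $X\in\mathcal S$. Since $X\in\mathcal C$ and $I$ is interior, we have $\lambda\leq\delta\scal X$. Thus $X\neq0$ and $|Y-X|\leq C\delta|X|$. Choose $\psi$ as above, and a member of $\mathcal L$ whose factor $N$ has curvature $X$ at the center. In an evolving frame which is parallel along radial geodesics, the function $\psi(\Rm_N+(\lambda-\delta R)I)$ is nonnegative and vanishes at the center. Applying $\partial_t-\Delta$ there, we get
$$
0\geq\psi(Q(X))-2\delta|\Ric(X)|^2\psi(I)\geq\tau|Y|^2-C\delta|X|^2 ,
$$
which is impossible for small $\delta$. Hence $\lambda=0$, which is~\eqref{improve}.

By Lemma~\ref{cones} and Schur's lemma, every member of $\mathcal L$ is locally a shrinking round cylinder on $\{R>0\}$. In particular $\nabla R\equiv0$ on every member. Hence $R(\cdot,0)\to1$ uniformly on each $B_k(L)$, and (C) follows.
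\end{proof}

In case (P), collapsing is excluded by convexity. The idea goes back to Gromoll and Meyer~\cite{GM}. Similar estimates, under global curvature bounds, appear in~\cite[Section 25]{H95} and~\cite{CKL}.

\begin{lemma}\label{injlem}
If a normalized sequence satisfies {\rm(P)} and $\diam(M_k,g_k(0))\to\infty$, then $\inj(x_k)\geq1$ at time $0$ along a subsequence. Hence a subsequence converges smoothly to a flow in $\Ath$ on $\RR^n$ with bounded curvature and $\KC>0$.
\end{lemma}

\begin{proof}
We work at time $0$. We may assume that $(M_k,x_k)$ converges in the pointed Gromov--Hausdorff sense to a noncompact Alexandrov space $(X,x)$ of nonnegative curvature. If $y_j\to\infty$ in $X$, the segments from $x$ to $y_j$ subconverge to a ray $\gamma$. By monotonicity, the comparison angles $\tilde\angle y_jx\gamma(r)$ then tend to zero uniformly in $r\geq1$. It follows that there is $L\geq4$ such that each $y\in X$ with $d(x,y)=L$ admits a ray $\gamma$ from $x$ with
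\begin{equation}\label{ray}
d(y,\gamma(r))\leq r-L/2\qquad\text{for all }r\geq L .
\end{equation}
By (P), the sectional curvatures on $B_k(L+3)$ are at least some $c\in(0,1)$ for large $k$. Fix $r>L+2+4/c$ and set
$$
b=r-d\big(\,\cdot\,,M_k\setminus B_k(r)\big).
$$
Then $b(x_k)=0$. Applying~\eqref{ray} to $\gamma(r+1)$, we see that $b>0$ on $\{d(x_k,\cdot)=L\}$ for large $k$.

We claim that $b$ has no interior local maximum along any geodesic $\beta$ in $B_k(L+2)$. Suppose it has one at $z$. Let $\sigma$ be a segment, of length $l>4/c$, from $z$ to a nearest point $q$ of $M_k\setminus B_k(r)$. Then $d(q,\cdot)$ has a local minimum along $\beta$ at $z$, so $\beta'\perp\sigma'$. Let $E$ be the parallel extension of $\beta'$ along $\sigma$. The second variation formula for the field $(1-s/l)E(s)$ gives $0\leq1/l-c/4$, a contradiction.

Let $K=\{y: d(x_k,y)\leq L,\ b(y)\leq0\}$, and let $y$ minimize the injectivity radius on this compact set. Suppose that $i=\inj(y)<1$. There are no conjugate points within distance $1$, so Klingenberg's lemma gives a geodesic loop $\beta$ at $y$ of length $2i$, whose midpoint $y'$ is a nearest cut point of $y$. By the claim, $b\leq b(y)\leq0$ along $\beta$. Hence $\beta$ never reaches distance $L$ from $x_k$, and $y'\in K$. It follows that $\inj(y')=i$, and Klingenberg's lemma at $y'$ shows that $\beta$ is a closed geodesic. The maximum of $b$ on $\beta$ contradicts the claim. So $\inj(x_k)\geq1$.

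The smooth limit is noncompact and positively curved at time $0$. It is diffeomorphic to $\RR^n$ by~\cite{GM}, and Lemma~\ref{tri} applies.
\end{proof}

We write $\rho=R^{-1/2}$. A point $z$ is an \emph{$\eps$--neck point} if, after rescaling to $R(z)=1$, it has a neighborhood which is $\eps$--close in $C^{[1/\eps]}$ to the round cylinder $\SS^{n-1}\times(-1/\eps,1/\eps)$ of scalar curvature $1$, with $z$ on the central sphere. We fix a small $\eps=\eps(n)$. The injectivity radius at an $\eps$--neck point is then close to that of the cylinder, and
\begin{equation}\label{neckvol}
\vol B(z,\rho(z))\geq v_0\,\rho(z)^n,\qquad v_0=v_0(n)>0 .
\end{equation}

\begin{lemma}\label{soliton}
Let $(N,g,f)$, with $\Ric=\nabla^2f$, be a steady soliton whose flow belongs to $\Ath$. Suppose that $\KC>0$ and that $R$ attains its maximum, equal to $1$, at $p$. Then for every $D$ there is a compact domain containing $B(p,D)$ whose boundary consists of $(\eps/2)$--neck points.
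\end{lemma}

\begin{proof}
From $\nabla R=-2\Ric(\nabla f)$ we get $\nabla f(p)=0$ and $R+|\nabla f|^2=1$. Normalize $f(p)=0$. The function $f$ is strictly convex and proper, $f\leq d(p,\cdot)$, and the level sets $\{f=s\}$, $s>0$, are diffeomorphic to $\SS^{n-1}$.

We first check that $\sup Rf^2=\infty$ (compare~\cite[Section 20]{H95}). The tensor $E=\frac12Rg-\Ric$ is positive definite and divergence free, so $\mathrm{div}(E(\nabla f))=\langle E,\Ric\rangle>0$. The flux of $E(\nabla f)$ through $\{f=s\}$ is therefore increasing, and $\int_{\{f=s\}}R\geq a>0$ for $s\geq1$. Since $R=\Delta f$, the function
$$
J(s)=\int_{\{f\leq s\}}R=\int_{\{f=s\}}|\nabla f|
\qquad\text{satisfies}\qquad
a\leq J'(s)\leq J(s)\max_{\{f=s\}}\frac{R}{1-R}\,.
$$
Thus $J$ is unbounded, which would be impossible if $R\leq C/f^2$.

Point selection now gives $y_j\to\infty$ with $R(y_j)d(p,y_j)^2\to\infty$ and $R\leq4R(y_j)$ on $B(y_j,j\rho(y_j))$. By~\eqref{harnack}, the flows rescaled by $R(y_j)$ form a normalized sequence. By Toponogov's theorem any smooth limit of it splits off a line~\cite[Theorem 5.35]{MT}. So Lemma~\ref{injlem} excludes (P), and we may assume (C). The soliton identity
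$$
\partial_tR=-\langle\nabla R,\nabla f\rangle=2\Ric(\nabla f,\nabla f)
$$
then gives $R^2\leq C|\nabla R|=o(R^{3/2})$ at $y_j$, that is, $R(y_j)\to0$. It also gives $\Ric(\nabla f,\nabla f)=O(R^2)$ on the balls in (C). Hence, in the metric $R(y_j)g$, the functions $f_j=R(y_j)^{1/2}(f-f(y_j))$ satisfy
$$
|\nabla f_j|\to1,\qquad \nabla^2f_j\to0,\qquad\Ric(\nabla f_j,\nabla f_j)\to0
$$
uniformly at bounded distance from $y_j$.

By the Gauss equation, the sectional curvatures of $\Sigma_j=\{f_j=0\}$ tend to $\frac1{(n-1)(n-2)}$ at bounded distance from $y_j$. By Myers' argument $\Sigma_j$ has bounded diameter, so this convergence holds on all of $\Sigma_j$. Since $\Sigma_j$ is simply connected, Klingenberg's injectivity radius estimate for $1/4$--pinched manifolds bounds its area from below. The area of $\{f_j=s\}$ increases with $s$, by convexity. So the region $\{0\leq f_j\leq1\}$, which lies at bounded distance from $y_j$, has volume bounded from below.

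We can therefore take a smooth pointed limit. The limit of $f_j$ has parallel unit gradient, and its zero set is a round $\SS^{n-1}$. Thus the limit is the round cylinder, and $\{f\leq f(y_j)\}$ is the required domain for large $j$.
\end{proof}

The next lemma continues a neck along a segment, almost up to its end.

\begin{lemma}\label{cont}
There are constants $L$ and $D$, depending only on $n$ and $\theta$, with the following property. Consider the time $0$ slice of a flow in $\Ath$ with bounded curvature, and a point $p$ with $R(p)=1$. If a segment from $p$ to $y$ contains an $\eps$--neck point at distance greater than $D$ from $p$, then it contains an $\eps$--neck point $z$ with $d(y,z)\leq L\rho(z)$.
\end{lemma}

\begin{proof}
We claim that, for $L$ large, an $\eps$--neck point $z$ which is the midpoint of a segment of length $2L\rho(z)$ is an $(\eps/2)$--neck point. If not, take counterexamples with $L\to\infty$ and $R(z)=1$. By~\eqref{neckvol} and Lemma~\ref{volcurv} they subconverge to a nonflat flow in $\Ath$ whose time $0$ slice contains a line. By Lemma~\ref{tri} this slice is $(\SS^{n-1}/\Gamma)\times\RR$. A nontrivial $\Gamma$ would at least halve the injectivity radius, so $\Gamma$ is trivial. This contradiction proves the claim.

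If $z$ is an $\eps$--neck point with $d(p,z)\leq L\rho(z)$, then Lemma~\ref{volcurv} gives $1=R(p)\leq C\rho(z)^{-2}$. Hence $d(p,z)\leq D:=L\sqrt C$.

Now let $\sigma:[0,l]\to M$ be the given segment, and suppose that the conclusion fails. Let $Z$ be the nonempty set of $s\in(D,l]$ such that $\sigma(s)$ is an $\eps$--neck point. For $s\in Z$, both $s$ and $l-s$ exceed $L\rho(\sigma(s))$, so $\sigma(s)$ is an $(\eps/2)$--neck point. All points within a fixed small multiple of $\rho(\sigma(s))$ from it are then $\eps$--neck points. Hence $Z$ is open and closed in $(D,l]$. So $l\in Z$, and $z=y$ satisfies the conclusion after all.
\end{proof}

\begin{prop}\label{noncoll}
A simply connected nonflat flow in $\Ath$ with bounded curvature is noncollapsed. Hence it is a model solution.
\end{prop}

\begin{proof}
The second statement follows from the first by Lemma~\ref{kappa}. By Lemma~\ref{tri} we may assume that $\KC>0$.

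\smallskip
\emph{Case 1: $\sup|t|R<\infty$ and $M$ is noncompact.} A complete noncompact manifold with sectional curvatures in $(0,\Lambda]$ has injectivity radius at least $\pi/\sqrt\Lambda$, see~\cite{GM,CKL}. So $\inj g(t)\geq c\sqrt{|t|}$, and Lemma~\ref{reduced} applies.

\smallskip
\emph{Case 2: $\sup|t|R<\infty$ and $M$ is compact.} The distance distortion estimate~\cite[Section 17]{H95} gives $\diam g(t)\leq C\sqrt{|t|}$ for $t\leq-1$. Given any $t_k\to-\infty$, rescale at a maximum point of $R(\cdot,t_k)$. By~\eqref{harnack} we obtain a normalized sequence, and its diameters are bounded.

Suppose that a subsequence satisfies (C). Then the least Ricci eigenvalue is everywhere simple. As $M$ is simply connected, there is a global unit $1$--form $\xi_k$ in the corresponding eigenspace, and $\sup|\nabla\xi_k|\to0$. On the other hand, the first nonzero eigenvalue of the Laplacian on functions is bounded away from zero, because $\Ric\geq0$ and the diameters are bounded. On the cylinder of radius one, the Weitzenb\"ock curvature term on $2$--forms has eigenvalues $n-2$ and $2(n-3)$, which are positive. So the spectrum of the Hodge Laplacian on $2$--forms is also bounded away from zero. Since $b_1(M)=0$, the Hodge decomposition gives the same for $1$--forms:
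$$
\int_M|\xi_k|^2\leq C\int_M\big(|d\xi_k|^2+|d^*\xi_k|^2\big),
$$
with $C$ independent of $k$. This is absurd for large $k$.

Thus every such sequence has a subsequence satisfying (P). It follows that $\KC\geq cR$ on $M\times(-\infty,0]$ for some $c>0$. By~\cite[Theorem 2]{BHS} the flow is the shrinking sphere.

\smallskip
\emph{Case 3: $\sup|t|R=\infty$.} Following~\cite[Section 16]{H95}, choose $(x_k,t_k)$ at which $|t|(t+k)R$ is at least $1-1/k$ times its supremum over $M\times[-k,0]$. Put $Q_k=R(x_k,t_k)$ and $g_k(t)=Q_k\,g(t_k+t/Q_k)$. Then $Q_k|t_k|\to\infty$ and $Q_k(t_k+k)\to\infty$. In particular $t_k\to-\infty$. The flows $g_k$ exist on intervals exhausting $\RR$ and satisfy $R\leq1+o(1)$ on $M\times(-\infty,S]$ for every $S$. So they form a normalized sequence and, by Shi's estimates, $\partial_tR(x_k,0)\to0$.

This excludes (C), and we may assume (P). The diameters of $g_k(0)$ tend to infinity. Otherwise, along a subsequence, $M$ would be compact with $R\geq c>0$ at time $0$, and $g_k$ would become singular by time $n/(2c)$. By Lemmas~\ref{injlem} and~\ref{tri}, a subsequence converges to a positively curved eternal flow on $\RR^n$, whose scalar curvature attains its space--time maximum at the base point. Such a flow is a steady gradient soliton~\cite{H93,B09}.

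Let $L$ and $D$ be as in Lemma~\ref{cont}. By Lemma~\ref{soliton} and smooth convergence, for large $k$ there is a compact domain $\Omega_k\supset B_k(2D)$ in $(M,g_k(0))$, of uniformly bounded diameter, whose boundary consists of $\eps$--neck points. We deduce that there is $\Lambda\geq1$, independent of $k$, such that
\begin{equation}\label{near}
\text{every $y\in M$ satisfies $d(y,z)\leq\Lambda\rho(z)$ for some $\eps$--neck point $z$.}
\end{equation}
For $y\in\Omega_k$, take any $z\in\partial\Omega_k$ and use $\rho\geq1/2$. For $y\notin\Omega_k$, a segment from $x_k$ to $y$ crosses $\partial\Omega_k$, and Lemma~\ref{cont} applies.

Suppose that $R\leq r^{-2}$ on $B(y,r)$, and let $z$ be as in~\eqref{near}. Then $r\leq2\Lambda\rho(z)$, since otherwise $z\in B(y,r)$ and so $r\leq\rho(z)$. By the Bishop--Gromov theorem and~\eqref{neckvol},
$$
\frac{\vol B(y,r)}{r^n}\geq\frac{\vol B(y,2\Lambda\rho(z))}{(2\Lambda\rho(z))^n}\geq\frac{v_0}{(2\Lambda)^n}\,.
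$$
So the metrics $g(t_k)$ are uniformly noncollapsed at all scales, and Lemma~\ref{reduced} applies.
\end{proof}

It remains to bound the curvature. As in~\cite{CL}, we use the principle that an open manifold of positive curvature has no arbitrarily small necks~\cite[Proposition 2.2]{CZ}. We need a version in which the metric varies and the necks may be collapsed. We call a point $y$ \emph{$\delta$--thin} if there is a unit vector $\xi\in T_yM$ such that every segment from $y$ of length at least $\delta$ starts at an angle at most $\delta$ from $\xi$ or from $-\xi$.

\begin{lemma}\label{thin}
Let $g_k$ and $g$ be complete metrics of positive sectional curvature on a noncompact manifold $M$, with $g_k\to g$ locally smoothly. Then there are no points $y_k$ which are $\delta_k$--thin for $g_k$ with $\delta_k\to0$.
\end{lemma}

\begin{proof}
Suppose there are, and fix $p\in M$. We work in $(M,g_k)$ and omit the index $k$. The points $y$ must leave every compact set, so $D=d(y,p)\to\infty$. Let $U^\pm$ be the set of endpoints of those segments from $y$, of length at least $\delta$, which start within angle $\delta$ of $\pm\xi$. These two closed sets cover $M\setminus B(y,\delta)$. By Toponogov's theorem, if $u$ and $v$ belong to the same one and $d(y,u)\leq d(y,v)$, then
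\begin{equation}\label{hinge}
d(u,v)\leq d(y,v)-d(y,u)+2\delta\,d(y,u).
\end{equation}
Let $\sigma$ be a ray from $y$. We may assume that it starts near $\xi$. After passing to a subsequence, one of two cases occurs for all $k$.

Assume first that $p\in U^+$, or that there is $w\in U^+\cap U^-$ with $r=d(y,w)\leq3D$. We claim that
\begin{equation}\label{line}
d(p,\sigma(3D))\leq(2+8\delta)D .
\end{equation}
If $p\in U^+$, this follows from~\eqref{hinge}. If $p\notin U^+$ and $r\geq D$, apply~\eqref{hinge} to the pairs $p,w$ and $w,\sigma(3D)$. If $p\notin U^+$ and $r<D$, let $\gamma$ be a segment from $y$ to $p$. Then~\eqref{hinge} gives $d(\gamma(r),\sigma(r))\leq4\delta r$, so $d(p,\sigma(D))\leq4\delta D$ by the monotonicity of comparison angles, and~\eqref{line} follows again. By~\eqref{line}, the comparison angle at $p$ between $y$ and $\sigma(3D)$ tends to $\pi$. The segments from $p$ to these two points then subconverge to a line in $(M,g)$, which contradicts the splitting theorem.

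In the remaining case, $p\in U^-$ and the sets $U^\pm$ are disjoint within distance $3D$ of $y$. By connectedness $B(p,1)\subset U^-$, whereas $q=\sigma(D)\in U^+$. Fix $a\in(0,1)$, independent of $k$, such that geodesics of length $2a$ centered at $p$ are minimizing. By the intermediate value theorem there is $v\in T_pM$ with $|v|=a$ such that the points $p^\pm=\exp_p(\pm v)$ have the same distance $l\leq2D+1$ from $q$. Segments from $q$ to $p^\pm$ stay within distance $2D+1$ of $y$, so they must meet $B(y,\delta)$. Hence $l\geq D$, and their points at distance $D$ from $q$ lie in $B(y,2\delta)$. The monotonicity of comparison angles at $q$ gives
$$
2a=d(p^+,p^-)\leq4\delta\,l/D\leq12\,\delta ,
$$
which is false for large $k$.
\end{proof}

\begin{prop}\label{bounded}
A simply connected flow in $\Ath$ has bounded curvature.
\end{prop}

\begin{proof}
By~\eqref{harnack} it suffices to bound $R$ on compact time intervals. By Lemma~\ref{tri} we may assume that $M$ is noncompact and $\KC>0$. Suppose that $R(x_k,t_k)\geq k^2$ with $t_k$ bounded.

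Write $Q=R(x_k,t_k)$. If $R>4Q$ at some point of $B_{t_k}(x_k,kQ^{-1/2})\times[t_k-k/Q,t_k]$, replace $(x_k,t_k)$ by that point, and repeat. The time steps and the distances are bounded by geometric series, and the metrics are nonincreasing in time. So all the points obtained lie in a compact subset of space--time, and the process stops. After it, the flows rescaled at $(x_k,t_k)$ form a normalized sequence, and we may assume that $t_k\to t_\infty\in(-\infty,0]$.

If (P) holds, then by Lemma~\ref{injlem} and Proposition~\ref{noncoll} a subsequence converges to the Bryant soliton. Rescalings of this soliton at points going to infinity converge to the cylinder. By a diagonal argument we can therefore move the points $x_k$, keeping $R(x_k,t_k)\to\infty$, so that (C) holds. Thus we may assume (C) in any case.

Let $\gamma$ be a segment from $x_k$ of fixed length $l$ in the rescaled metric. Since $\nabla\Ric\to0$, Myers' argument gives
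$$
\Ric(\gamma'(0),\gamma'(0))\leq(n-1)\pi^2/l^2+o(1).
$$
So $\gamma'(0)$ makes an angle at most $C/l+o(1)$ with the eigenline of the least Ricci eigenvalue. As $l$ is arbitrary and $R(x_k,t_k)\to\infty$, the points $x_k$ are $\delta_k$--thin for $g(t_k)$ with $\delta_k\to0$. This contradicts Lemma~\ref{thin} with $g=g(t_\infty)$.
\end{proof}

Now let $(M,g(t))$ be as in Theorem~\ref{main}, and let $b<T$. By Lemma~\ref{pic2}, the universal cover, restricted to $(-\infty,b]$ and translated in time, belongs to $\Ath$. It has bounded curvature by Proposition~\ref{bounded}, so it is a model solution by Proposition~\ref{noncoll}. Since $b$ is arbitrary, Theorem~\ref{main} is proved.

\section{Proof of Theorem~\ref{gap}}

The model solutions have $W=0$. By Theorem~\ref{main}, it is enough to show that the flow is uniformly PIC. Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of the Ricci tensor. In an eigenframe, \eqref{weyl} gives
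\begin{equation}\label{evol}
\frac{n-2}2\,\heat R_{ii}=-2\lambda_i^2+\frac{nR\lambda_i-R^2}{n-1}+|\Ric|^2+(n-2)\sum_jW_{ijij}\lambda_j .
\end{equation}
Since $|W|\leq cR$, the right side is at least $-C|\Ric|^2$. Also $\heat R=2|\Ric|^2$. So for large $\mu$ the function $\phi=\lambda_1+\mu R$ satisfies $\heat\phi\geq|\Ric|^2\geq\phi^2$ in the barrier sense wherever $\phi<0$. By Lemma~\ref{mp} we have $\lambda_1\geq-\mu R$, and hence
\begin{equation}\label{rmbound}
|\Rm|\leq CR .
\end{equation}

Let $n=4$. Every isotropic curvature has the form $2\big(R/6-\langle W\omega,\omega\rangle\big)$, where $\omega$ is a unit self--dual or anti--self--dual $2$--form. As $W$ is trace--free on each of these three--dimensional spaces, $\langle W\omega,\omega\rangle\leq|W|/\sqrt6$. Since $c<1/\sqrt6$, inequality~\eqref{upic} follows from~\eqref{rmbound}.

For $n\geq5$ we need the following estimate.

\begin{lemma}\label{four}
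Under the hypotheses of Theorem~\ref{gap} with $n\geq5$,
$$
\lambda_1+\lambda_2+\lambda_3+\lambda_4\geq\frac{5R}{2(n-1)}\,.
$$
\end{lemma}

\begin{proof}
For $x\in\RR$ put $\Phi_x=\lambda_1+\dots+\lambda_4-xR/(n-1)$. We first show that, for $x\leq5/2$,
\begin{equation}\label{transv}
\heat\Phi_x\geq c_0R^2\quad\text{at points where }\Phi_x=0,
\end{equation}
in the barrier sense, with $c_0=c_0(n)>0$. Scale so that $R=n-1$ at such a point, and write $\lambda_i=1-p_i$. Then $p_1\geq\dots\geq p_n$ and $\sum_ip_i=1$. Set
$$
P=\sum_{i\leq4}p_i=4-x\geq\frac32,\qquad q=\sum_{i\leq4}p_i^2,\qquad r=\sum_{i>4}p_i^2,\qquad\alpha=P+\frac{4-P}{n-1}\,.
$$
Summing~\eqref{evol} over $i\leq4$ and using $\sum_jW_{ijij}=0$, we obtain
$$
\frac{n-2}2\,\heat\Phi_x\geq G-(n-2)\sum_{i\leq4}\sum_jW_{ijij}\,p_j,
\qquad G=2P-\alpha+(\alpha-2)q+\alpha r .
$$
The mean of $p_5,\dots,p_n$ is $-\eta$, where $\eta=\frac{P-1}{n-4}$. Hence $p_4\geq-\eta$, and by convexity
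$$
q\leq q_0:=(P+3\eta)^2+3\eta^2\leq19P^2,\qquad r\geq r_0:=(n-4)\eta^2 .
$$
In particular $|p|=\sqrt{q+r}\leq5P+1+r$.

If $\alpha\geq2$, then $G\geq2P-\alpha+r\geq P/2+r$. So $G\geq3/4$ and $|p|\leq12\,G$.

If $\alpha<2$, then $P<2$ and $r_0\leq1$. A direct computation gives
$$
2P-\alpha+(\alpha-2)q_0+\alpha r_0=\frac{n-2}{n-4}\,(P-1)^2(1+n\eta)\geq\frac38\,.
$$
Since $\alpha\geq1$, we get $G\geq\frac38+(r-r_0)$, and $|p|\leq12+(r-r_0)\leq32\,G$.

In both cases $G\geq3/8$, and by the Cauchy--Schwarz inequality
$$
(n-2)\Big|\sum_{i\leq4}\sum_jW_{ijij}\,p_j\Big|\leq\sqrt2\,(n-2)|W||p|\leq\frac{\sqrt2}{100}\,|p|\leq\frac G2\,.
$$
This proves~\eqref{transv}.

Let $x_0$ be the infimum of $(n-1)(\lambda_1+\dots+\lambda_4)/R$ over space--time. It is finite by~\eqref{rmbound}. Suppose that $x_0<5/2$, and let $\phi=\Phi_{x_0+\delta}$ with $\delta>0$ small. At a point where $\phi<0$ we have $|\phi|\leq\delta R$, and $\Phi_x=0$ for some $x\in[x_0,x_0+\delta]$. By~\eqref{transv} and~\eqref{rmbound}, at that point
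$$
\heat\phi\geq(c_0-C\delta)R^2\geq\phi^2 .
$$
Lemma~\ref{mp} gives $\phi\geq0$, contrary to the definition of $x_0$.
\end{proof}

By~\eqref{weyl} and Lemma~\ref{four}, the left side of~\eqref{upic} is at least
$$
\frac2{n-2}\sum_{i=1}^4R_{ii}-\frac{4R}{(n-1)(n-2)}-6|W|\,\geq\,\frac{R}{2(n-1)(n-2)}
$$
in every orthonormal four--frame. Together with~\eqref{rmbound}, this shows that the flow is uniformly PIC, and Theorem~\ref{gap} follows.

\section{Proof of Theorem~\ref{lcf}}

We may assume that $M$ is simply connected. The curvature operator is nonnegative, by~\cite{Chen} for $n=3$ and by~\cite{Z1} (see also~\cite{CC}) for $n\geq4$. By Lemma~\ref{tri}, either the flow is Euclidean or $R>0$. For $n\geq4$ the result now follows from Theorem~\ref{gap}. Note that Lemma~\ref{pic2} is not needed in this case.

For $n=3$, we obtain noncollapsing directly from conformal flatness.

\begin{lemma}\label{static}
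There is $\kappa>0$ such that every complete, simply connected, locally conformally flat three--manifold of nonnegative sectional curvature is $\kappa$--noncollapsed at all scales.
\end{lemma}

\begin{proof}
With $A$ as in~\eqref{weyl}, consider the linear system
$$
\nabla u=\omega,\qquad\nabla\omega=-uA-vg,\qquad\nabla v=A(\omega)
$$
for functions $u,v$ and a $1$--form $\omega$. Its solutions are the parallel sections of the conformal tractor connection, which is flat on a locally conformally flat manifold~\cite{BEG}. As $M$ is simply connected, there is a global solution with any prescribed value at one point.

Suppose that $R\leq1$ on $B(x,1)$, and let $\beta$ be a unit speed geodesic loop at $x$ of length $l\leq1$. Choose the solution with $u=v=0$ and $\omega=\beta'(0)$ at $x$. In a parallel frame along $\beta$ the system has bounded coefficients, so $(u\circ\beta)'=\omega(\beta')\geq1-Cl$. Since $u\circ\beta$ has equal values at the two ends, $l\geq1/C$. Thus $\inj(x)$ and $\vol B(x,1)$ have universal lower bounds. The lemma follows by scaling.
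\end{proof}

Let then $n=3$ and $R>0$. If a sectional curvature vanishes at some time, the flow splits as $N^2\times\RR$ up to that time~\cite{H86}. Conformal flatness forces $N$ to be a round sphere, and as in Lemma~\ref{tri} the flow is the shrinking cylinder at all times.

Assume now that the sectional curvatures are positive. The proof of Proposition~\ref{bounded} shows that the curvature is bounded on $(-\infty,b]$ for each $b<T$. Only the reduction to (C) has to be changed. By Lemma~\ref{static}, the rescaled flows subconverge to a noncompact, nonflat, noncollapsed ancient solution with bounded curvature. By~\cite{B20} this is a quotient of the cylinder or the Bryant soliton, so (C) can be arranged as before. Lemmas~\ref{static} and~\ref{kappa} now show that the flow is a model solution. This proves Theorem~\ref{lcf}.

\begin{rem}
Theorem~\ref{gap} has no analogue in dimension three with the Cotton tensor $\mathrm C$ in place of $W$. On the ancient solution formed by Berger spheres, the rescaled local geometry tends to that of $\SS^2\times\RR$ as $t\to-\infty$. Hence, for every $c>0$, this solution satisfies $|\mathrm C|\leq cR^{3/2}$ on some interval $(-\infty,T)$.
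\end{rem}

\end{document}
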